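\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}
 \newtheorem{lemma}{Lemma}
 \newtheorem{corollary}[lemma]{Corollary}
 \newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
 \newtheorem{definition}{Definition}

\begin{document}

\title{On the Metric Ramsey Problem for the Hamming Cube and for $\ell_1^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This note concerns large subsets of the Hamming cube $\{0,1\}^d$ that are
close to Euclidean. Bartal, Linial, Mendel and Naor showed that the largest
subset which embeds into $\ell_2$ with distortion $\alpha$ has between
$2^{d(1-O(\log\alpha/\alpha^2))}$ and $O(2^{d(1-\Omega(1/\alpha^2))})$ points,
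where the lower bound comes from error-correcting codes. We close this gap by
proving that codes are optimal. The least Euclidean distortion of a subset of
density $2^{-m}$ is of order $\min\{d,\frac dm\log(1+\frac dm)\}^{1/2}$, and we
answer the same question for embeddings into $\ell_p$, for all $1<p<\infty$.
We then prove that the same formula gives the least distortion of a subset of
$\ell_1^d$ of Hausdorff dimension $d-m$. Thus, up to a constant factor, no
subset of $\ell_1^d$ is more Euclidean than the linear subspaces of the same
dimension found by Kashin, Garnaev and Gluskin.
\end{abstract}

\section{Introduction}\label{sec:intro}

Density theorems in Ramsey theory assert that a subset which occupies a
substantial part of a structure cannot be much simpler than the structure
itself. In this note the structure is the Hamming cube or the space
$\ell_1^d$, and a subset is simple when it embeds into $\ell_p$ with small
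distortion.

The \emph{distortion} of an injective map $f$ from a metric space $X$ to a
metric space $Y$ is the product of the Lipschitz constants of $f$ and of
$f^{-1}$. We write $c_Y(X)$ for the infimum of the distortions of all such
maps, and $c_p(X)$ when $Y=\ell_p$. The cube $\Omega_d=\{0,1\}^d$, the space
$\R^d$ and all their subsets carry the metric $\|x-y\|_1$. Logarithms are to
base $2$, and $c,C$ denote positive absolute constants whose values may change
from one statement to the next.

\begin{definition}[Ramsey function of a metric space]
For a finite metric space $X$, let $R_p(X;\alpha)$ be the largest cardinality
of a subset $S\subseteq X$ with $c_p(S)\le\alpha$.
\end{definition}

The study of such quantities was begun by Bourgain, Figiel and
Milman~\cite{bfm}, in analogy with Dvoretzky's theorem~\cite{dvo}. For the cube
the starting point is Enflo's theorem~\cite{enflocube} that
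$c_2(\Omega_d)=\sqrt d$. Bartal, Linial, Mendel and Naor extended it to large
subsets as follows.

\begin{theorem}[\cite{blmn0}]\label{thm:blmn}
For every $d$ and every $\alpha>1$,
\[
2^{d\left(1-\frac{\log(C\alpha)}{\alpha^2}\right)}\le R_2(\Omega_d;\alpha)\le
C\,2^{d\left(1-\frac{c}{\alpha^2}\right)}.
\]
\end{theorem}

The lower bound is attained by a code of minimum distance $d/\alpha^2$. The
upper bound is proved using Ball's notion of Markov type~\cite{ball} and
estimates on Krawtchouk polynomials. The two losses in the exponent differ by a
factor of order $\log\alpha$, and to the best of our knowledge this gap has
remained open. (A related density problem, that of finding metric copies of a
small cube inside a dense subset of $\Omega_d$, was recently studied by
Karamanlis and Kravaris~\cite{kk}.)

Our main result shows that the logarithm is necessary. For integers
$1\le m<d$ and for $1<p<\infty$ put
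\[
\Gamma=\Gamma(d,m)=\min\Big\{d,\ \frac dm\log\Big(1+\frac dm\Big)\Big\},
\qquad \theta_p=\min\Big\{1-\frac1p,\ \frac12\Big\}.
\]

\begin{theorem}\label{thm:cube}
For every $1<p<\infty$ and all integers $1\le m<d$,
\[
\frac{c}{p^2}\,\Gamma^{\theta_p}\le
\min\big\{c_p(S):\ S\subseteq\Omega_d,\ |S|\ge 2^{d-m}\big\}\le
C\,\Gamma^{\theta_p}.
\]
\end{theorem}

\begin{corollary}\label{cor:ramsey}
For every $d$ and every $2\le\alpha\le c\sqrt d$,
\[
2^{d\left(1-\frac{C\log\alpha}{\alpha^2}\right)}\le R_2(\Omega_d;\alpha)\le
2^{d\left(1-\frac{c\log\alpha}{\alpha^2}\right)}.
\]
\end{corollary}

For example, every subset of $\Omega_d$ of density $1/d$ has Euclidean
distortion $\Omega(\sqrt d)$, the same order as the whole cube.
Theorem~\ref{thm:blmn} gives only $\Omega(\sqrt{d/\log d})$ for such sets. The
lower bound of Theorem~\ref{thm:cube} also extends to every host of Markov type
greater than $1$; see Theorem~\ref{thm:hosts} and Proposition~\ref{prop:hosts}.

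The proof has two steps, as does the argument by which Bartal, Linial, Mendel and Naor
bound Ramsey functions at low distortion in~\cite{blmn1}. There a universality
property of random graphs places a complete bipartite graph inside every large
subset, and Enflo's generalized roundness inequality shows that this graph does
not embed well. In our problem the ambient space is given, and the
randomness lies in the configuration. The configuration has two scales: it
is a family of short steps that all lie inside one long step. We use the
roundness inequality for the bipartite graphs $K_{1,n}$, to turn an embedding
into a slowly varying map from which most coordinates of a point can be read.
The universality statement says that every large set contains a configuration
on which such a map fails.

\medskip
The second part of this note deals with Hausdorff dimension, $\dim_H$. Tao
asked for a nonlinear Dvoretzky theorem in which this replaces cardinality.
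Mendel and Naor~\cite{mn} proved that every compact metric space $X$ has a
subset of dimension at least $(1-\varepsilon)\dim_H X$ with Euclidean
distortion $O(1/\varepsilon)$, and that this is sharp for certain spaces built
from expanders. Their subsets are almost ultrametric, and for such subsets the
bound cannot be improved even in $\R^d$~\cite{lmm}. In $\ell_1^d$, however,
linear subspaces do much better.

\begin{theorem}[Kashin~\cite{kashin}, Garnaev and Gluskin~\cite{gg}]\label{thm:gg}
For all integers $1\le m<d$ there is a linear subspace $F\subseteq\R^d$ of
codimension $m$ such that $\|x\|_2\le C\sqrt{\Gamma/d}\,\|x\|_1$ for every
$x\in F$. Up to the value of $C$, no subspace of codimension $m$ satisfies a
better inequality.
\end{theorem}

In particular $c_2(F)\le C\sqrt\Gamma$. We prove that nothing is gained by
allowing arbitrary subsets and arbitrary embeddings.

\begin{theorem}[Ramsey problem for Hausdorff dimension]\label{thm:hausdorff}
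For every $1<p<\infty$ and all integers $1\le m<d$,
\[
\frac{c}{p^2}\,\Gamma^{\theta_p}\le
\inf\big\{c_p(E):\ E\subseteq\ell_1^d,\ \dim_H E\ge d-m\big\}\le
C\,\Gamma^{\theta_p}.
\]
\end{theorem}

The optimality assertion of Theorem~\ref{thm:gg} is the case in which $E$ is a
subspace and the embedding is the identity map into $\ell_2^d$. Our proof does
not use that assertion. The upper bounds in Theorems~\ref{thm:cube}
and~\ref{thm:hausdorff} come from known constructions, and the lower bounds are
the new part.

\section{An Upper Bound For Subsets of the Cube}\label{sec:cube}

In this section we prove Theorem~\ref{thm:cube}. The argument uses the size of
a set only through the fact that its neighborhoods grow slowly, so we present
it in a form that also covers $\ell_1^d$. Let $G$ be either the group
$\Z_2^d=\Omega_d$, with the Hamming metric and counting measure, or the group
$\R^d$, with the $\ell_1$ metric and Lebesgue measure. In both cases the
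distance is written $\|x-y\|_1$, the measure is written $\vol$, and
$e_1,\ldots,e_d$ are the unit vectors. For $U\subseteq G$, let $U_r$ be the set
of points at distance at most $r$ from $U$.

\begin{definition}
Let $k\ge1$ be an integer and let $m\ge0$. A Borel set $U\subseteq G$ with
$0<\vol(U)<\infty$ is called \emph{$(k,m)$-thick} if
\[
\vol(U_{jk})\le (j+1)^m\vol(U)\qquad\text{for } j=1,\ldots,d.
\]
The pair $(k,m)$ is called \emph{admissible} if $d\ge2^{160}k$ and
$m\le\frac{k}{16}\log\frac dk$.
\end{definition}

No attempt is made to optimize constants. Note that a subset of $\Omega_d$ with
at least $2^{d-m}$ points is $(k,m)$-thick for every $k$.

Define $\chi:G\to(\R^2)^d$ by $\chi_i(x)=(\cos\pi x_i,\sin\pi x_i)$. We denote
the Euclidean norm by $|\cdot|$ on $\R^2$ and by $\|\cdot\|$ on $(\R^2)^d$.
Adding $e_i$ to $x$ reverses the sign of the unit vector $\chi_i(x)$ and leaves
the other entries unchanged. Moreover,
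\begin{equation}\label{eq:chi}
\|\chi(x)-\chi(y)\|^2\le\min\{4d,\ 8\|x-y\|_1\}.
\end{equation}
The universality property of thick sets is that no slowly varying map can
approximate $\chi$ on them.

\begin{proposition}\label{prop:universal}
Let $(k,m)$ be admissible and let $U\subseteq G$ be $(k,m)$-thick. There is no
Borel map $v:U\to(\R^2)^d$ such that for all $x,y\in U$,
\begin{align}
\|v(x)-\chi(x)\|^2&\le 2^{-11}d,\label{eq:close}\\
\|v(x)-v(y)\|^2&\le\frac{k}{144}\Big(1+\frac{\|x-y\|_1}{k}\Big)^2.
\label{eq:slow}
\end{align}
\end{proposition}

Here is the idea. There are about $(d/k)^k$ ways to change $k$ coordinates, so
$U$ contains many pairs of points at distance about $k$. By~\eqref{eq:slow},
the map $v$ hardly moves along such a short step. This is not yet a
contradiction, since the steps available in $U$ may all use coordinates on
which $v$ and $\chi$ disagree. A much longer step cannot be confined to those
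coordinates, so $v$ has to follow it. We take the short steps to be parts of a
long step. They are then forced into a small set of coordinates, and too few of
them remain. A comparison of the number of sparse vectors with a volume bound
also underlies the proof of the linear lower bound in~\cite{fpru}.

We use the following form of Chernoff's bound. If $Z$ is a sum of independent
$\{0,1\}$-valued random variables with $\E Z\le\mu$, then for every $s>0$,
\begin{equation}\label{eq:chernoff}
\Pr[Z\ge s]\le(e\mu/s)^s.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:universal}]
Suppose that $v$ exists. Put
\[
\delta=2^{-11},\qquad h=d/k,\qquad M=\lfloor h^{1/8}\rfloor,\qquad t=kM,\qquad
B=\lfloor d/t\rfloor .
\]
Since $h\ge2^{160}$, we have $M\ge4(\log h)^2$, $t\le\delta d$ and
$B\ge d/(2t)$. Fix disjoint sets $I_1,\ldots,I_t\subseteq\{1,\ldots,d\}$ of
size $B$. For $N=(N_1,\ldots,N_t)\in I_1\times\cdots\times I_t$ write
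$e_N=\sum_j e_{N_j}$, and use the same notation for subtuples of $N$. If $N$ is
uniformly distributed and $W\subseteq\{1,\ldots,d\}$ is fixed, then
\begin{equation}\label{eq:mean}
\E\,|\{j:N_j\in W\}|\le\frac{|W|}{B}\le\frac{2t|W|}{d}.
\end{equation}

\medskip\noindent\emph{The long step.}
For $x\in U$ let $E(x)=\{i:|v_i(x)-\chi_i(x)|>1/2\}$. By~\eqref{eq:close},
$|E(x)|\le4\delta d$. Let $V\subseteq U_t$ be the set of those $z$ for which
$z+e_N\in U$ for some $N$. For $z\in V$, let $N^*$ be the lexicographically
first such $N$, and put
\[
z^*=z+e_{N^*},\qquad F(z)=\{i:|v_i(z^*)-\chi_i(z)|>1/2\}.
\]
Every element of $F(z)$ either lies in $E(z^*)$ or is an entry of $N^*$. Hence
$|F(z)|\le4\delta d+t\le5\delta d$.

Choose $x\in U$ and $N$ uniformly and independently, and let $z=x-e_N\in V$.
Call an index $j$ \emph{hidden} if $N_j\in E(x)\cup F(z)$. For $i=N_j$ we have
$|\chi_i(x)-\chi_i(z)|=2$. Therefore
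\begin{equation}\label{eq:visible}
|v_{N_j}(x)-v_{N_j}(z^*)|\ge1\qquad\text{whenever $j$ is not hidden.}
\end{equation}

We claim that the expected number of hidden indices is at most $t/8$. Since $N$
is independent of $x$, \eqref{eq:mean} shows that the expected number of $j$
with $N_j\in E(x)$ is at most $8\delta t$. The point $z$ does depend on $N$, so
$F(z)$ needs a different argument. For a fixed $\zeta\in V$, \eqref{eq:mean}
and~\eqref{eq:chernoff} give
\[
\Pr_N\big[\,|\{j:N_j\in F(\zeta)\}|\ge t/32\,\big]\le(320e\delta)^{t/32}\le2^{-t/32}.
\]
For each $N$, the map $x\mapsto x-e_N$ preserves measure and sends $U$ into
$V$. Consequently
\begin{align*}
\Pr_{x,N}\big[\,|\{j:N_j\in F(z)\}|\ge t/32\,\big]
&\le\frac1{\vol(U)}\int_V\Pr_N\big[\,|\{j:N_j\in F(\zeta)\}|\ge t/32\,\big]\,d\zeta\\
&\le\frac{\vol(U_t)}{\vol(U)}\,2^{-t/32}\le(M+1)^m\,2^{-t/32}.
\end{align*}
Now $m\log(M+1)\le\frac k{16}(\log h)^2\le t/64$, so this probability is at
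most $2^{-t/64}\le1/32$. The expected number of hidden indices is therefore at
most $8\delta t+t/32+t/32\le t/8$, as claimed.

\medskip\noindent\emph{The short steps.}
Split $\{1,\ldots,t\}$ into $M$ sets of size $k$. In one of these sets, say
$J$, the expected number of hidden indices is at most $k/8$. Call the pair
$(x,N)$ \emph{good} if at most $k/4$ indices of $J$ are hidden. By Markov's
inequality, $(x,N)$ is good with probability at least $1/2$.

Write $N=(D,N')$, where $D=(N_j)_{j\in J}$, and substitute $y=x-e_D\in U_k$. We
get
\[
\frac12\le\frac1{\vol(U)}\,\E_{N'}\int_{U_k}
\Pr_D\big[\,y+e_D\in U\text{ and }(y+e_D,(D,N'))\text{ is good}\,\big]\,dy .
\]
Since $\vol(U_k)\le2^m\vol(U)$, we can fix $y$ and $N'$ so that the set
$\mathcal D$ of tuples $D$ for which this event occurs satisfies
\begin{equation}\label{eq:many}
\Pr_D[D\in\mathcal D]\ge2^{-m-1}.
\end{equation}
The point $z=y-e_{N'}$, and with it $z^*$, is the same for all
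$D\in\mathcal D$.

Fix $D^0\in\mathcal D$, put $x^0=y+e_{D^0}$, and let
\[
Q=\{i:|v_i(x^0)-v_i(z^*)|\ge1/2\}.
\]
Both $x^0$ and $z^*$ lie in $U$ and are at distance $t$ from $z$. So
by~\eqref{eq:slow},
\[
|Q|\le4\,\|v(x^0)-v(z^*)\|^2\le4\cdot\frac k{144}(1+2M)^2\le\frac{kM^2}4 .
\]
Now take any $D\in\mathcal D$, and let $x=y+e_D$. Since $\|x-x^0\|_1\le2k$,
\eqref{eq:slow} gives $\|v(x)-v(x^0)\|^2\le k/16$. Thus at most $k/4$
coordinates $i$ satisfy $|v_i(x)-v_i(x^0)|\ge1/2$. If $j\in J$ is not hidden
and $D_j$ is not one of these coordinates, then $D_j\in Q$
by~\eqref{eq:visible}. It follows that every $D\in\mathcal D$ has at least
$k/2$ of its entries in $Q$.

On the other hand, for a uniformly random $D$ the expected number of entries in
$Q$ is at most
\[
\frac{2t|Q|}d\le\frac k2\cdot\frac{M^3}h\le\frac k2\,h^{-5/8}.
\]
By~\eqref{eq:chernoff},
\[
\Pr_D[D\in\mathcal D]\le\big(eh^{-5/8}\big)^{k/2}\le h^{-k/4}
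<\tfrac12h^{-k/16}\le2^{-m-1}.
\]
This contradicts~\eqref{eq:many}.
\end{proof}

We next isolate the property of the host that is needed in order to produce a
map $v$ from an embedding.

\begin{definition}
Let $1\le p\le2$ and $K\ge1$. A metric space $(Y,\rho)$ has the
\emph{$(p,K)$-extension property} if the following holds for all finite sets
$A\subseteq A'\subseteq Y$ and all $n$. Every map $\Phi:A\to\ell_2^n$ with
$\|\Phi(a)-\Phi(b)\|_2^2\le\rho(a,b)^p$ on $A$ has an extension to $A'$ with
$\|\Phi(a)-\Phi(b)\|_2^2\le K^2\rho(a,b)^p$ on $A'$.
\end{definition}

The property is unchanged when $\rho$ is multiplied by a constant.

\begin{proposition}\label{prop:hosts}
\begin{enumerate}
\item For $1\le p\le2$, the space $\ell_p$ has the $(p,1)$-extension property.
\item For $2<p<\infty$, the space $\ell_p$ has the $(2,C\sqrt p)$-extension
property.
\item A metric space of Markov type $p\in[1,2]$ with constant $L$ has the
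$(p,CL^{p/2})$-extension property.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:distortion}
Let $(Y,\rho)$ have the $(p,K)$-extension property. Let $(k,m)$ be admissible,
let $U\subseteq G$ be $(k,m)$-thick, and let $A\subseteq G$ be a finite set
with $U\subseteq A_{2k}$. Then for every $1$-Lipschitz map $f:A\to Y$ there are
$x,y\in A$ such that
\[
\|x-y\|_1\ge2^{-18}K^{-2}d\qquad\text{and}\qquad
\rho(f(x),f(y))^p<2^{14}K^2dk^{p-1}.
\]
In particular, $c_Y(A)\ge2^{-32}K^{-4}(d/k)^{1-1/p}$.
\end{proposition}

We postpone the proofs of these two propositions and first derive the results
stated in the introduction. The next lemma chooses the scale $k$.

\begin{lemma}\label{lem:scale}
Let $1\le m<d$ be integers and put $k=\lceil64d/\Gamma\rceil$. Then
$d/k\ge\Gamma/65$, and either $\Gamma\le2^{167}$ or $(k,2m)$ is admissible.
\end{lemma}

\begin{proof}
Let $\kappa=d/\Gamma=\max\{1,m/\log(1+d/m)\}$. Then $1\le\kappa\le m$ and
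$k\le65\kappa$, which is the first assertion. If $\Gamma>2^{167}$, then
$h=d/k\ge2^{160}$. In this case $1+d/m\le1+d/\kappa\le1+65h\le h^2$, and so
\[
\frac k{16}\log h\ge2\kappa\log\Big(1+\frac dm\Big)\ge2m.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:hosts}
Let $Y$ have the $(p,K)$-extension property, and let $1\le m<d$ be integers.
Then every $S\subseteq\Omega_d$ with $|S|\ge2^{d-m}$ satisfies
$c_Y(S)\ge cK^{-4}\Gamma^{1-1/p}$.
\end{theorem}

\begin{proof}
If $\Gamma\le2^{167}$, this follows from $c_Y(S)\ge1$. Otherwise take $k$ from
Lemma~\ref{lem:scale}. The set $S$ is $(k,2m)$-thick, and we apply
Proposition~\ref{prop:distortion} with $U=A=S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
The lower bound follows from Theorem~\ref{thm:hosts} and
Proposition~\ref{prop:hosts}.

For the upper bound we use a code, as in~\cite{blmn0}. Let $\kappa=d/\Gamma$
and $r=\lfloor\kappa/4\rfloor$. Let $S\subseteq\Omega_d$ be a maximal set whose
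pairwise distances exceed $r$. If $r=0$, then $S=\Omega_d$. If $r\ge1$, then
$\kappa=m/\log(1+u)$ with $u=d/m$, and a ball of radius $r$ has at most
\[
(ed/r)^r\le\big(4eu\log(1+u)\big)^{\kappa/4}\le(4eu^2)^{\kappa/4}\le(1+u)^\kappa=2^m
\]
points. The balls of radius $r$ around the points of $S$ cover $\Omega_d$, so
$|S|\ge2^{d-m}$.

All nonzero distances in $S$ lie between $\kappa/4$ and $d$, and
$\|x-y\|_p=\|x-y\|_1^{1/p}$ on $\Omega_d$. Hence the identity map shows that
$c_p(S)\le(4\Gamma)^{1-1/p}$. This is the required bound for $p\le2$. For $p>2$
we have $c_p(S)\le c_2(S)$ by Dvoretzky's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
The lower bound is contained in Theorem~\ref{thm:blmn}. For the upper bound,
let $c_1\le1$ be an absolute constant such that the minimum in
Theorem~\ref{thm:cube} for $p=2$ is at least $\sqrt{c_1\Gamma}$. Suppose that
$4\le\alpha^2<c_1d$ and $c_2(S)\le\alpha$, and write $|S|=2^{d-m_0}$. Since
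$\Gamma(d,1)=d$, we have $m_0>1$. Let $m=\lceil m_0\rceil\le2m_0$. It suffices
to show that $u=d/m$ is at most $\alpha^2/(c_1\log\alpha)$. This is clear if
$u\le\alpha$. If $u>\alpha$, then $m<d$ and
$\Gamma(d,m)\le\alpha^2/c_1<d$. Therefore
$u\log\alpha\le u\log(1+u)=\Gamma(d,m)\le\alpha^2/c_1$.
\end{proof}

\medskip
We now turn to Propositions~\ref{prop:hosts} and~\ref{prop:distortion}.
Following Enflo~\cite{enfloroundness}, a metric space $(Y,\rho)$ has
\emph{generalized roundness} $p$ if for all
$a_1,\ldots,a_n,b_1,\ldots,b_n\in Y$,
\begin{equation}\label{eq:roundness}
\sum_{i,j=1}^n\big(\rho(a_i,a_j)^p+\rho(b_i,b_j)^p\big)\le
2\sum_{i,j=1}^n\rho(a_i,b_j)^p.
\end{equation}
For $1\le p\le2$, the space $\ell_p$ has generalized roundness $p$;
see~\cite{ltw,blmn1}. The next lemma is classical. Its proof is Kirszbraun's
argument~\cite{kirszbraun}, in the H\"older form due to Minty~\cite{minty}. We
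include it to show where~\eqref{eq:roundness} enters.

\begin{lemma}\label{lem:roundness}
A metric space of generalized roundness $p\in[1,2]$ has the $(p,1)$-extension
property.
\end{lemma}

\begin{proof}
Take all the $b_j$ in~\eqref{eq:roundness} equal to a single point $b$, and
allow repetitions among the $a_i$. By continuity, for every probability vector
$(\lambda_a)$ on a finite set $A\subseteq Y$,
\begin{equation}\label{eq:star}
\sum_{a,a'\in A}\lambda_a\lambda_{a'}\rho(a,a')^p\le2\sum_{a\in A}\lambda_a\rho(a,b)^p.
\end{equation}
It is enough to extend $\Phi:A\to\ell_2^n$ to one new point $b$. Let $w$
minimize the function
\[
\psi(w)=\max_{a\in A}\big(\|w-\Phi(a)\|_2^2-\rho(a,b)^p\big).
\]
Then $w$ lies in the convex hull of those points $\Phi(a)$ for which the
maximum is attained. Otherwise a small move towards this hull would decrease
$\psi$. Write $w=\sum\lambda_a\Phi(a)$, with $\lambda$ supported on those $a$.
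Then
\[
\psi(w)=\frac12\sum_{a,a'}\lambda_a\lambda_{a'}\|\Phi(a)-\Phi(a')\|_2^2
-\sum_a\lambda_a\rho(a,b)^p,
\]
which is at most $0$ by~\eqref{eq:star}. We may therefore set $\Phi(b)=w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hosts}]
Part 1 follows from Lemma~\ref{lem:roundness}.

Recall that $(Y,\rho)$ has Markov type $p$ with constant $L$ if
\[
\E\,\rho(g(Z_t),g(Z_0))^p\le L^p\,t\,\E\,\rho(g(Z_1),g(Z_0))^p
\]
for every stationary reversible Markov chain $(Z_t)$ on a finite set, every map
$g$ from this set to $Y$, and every $t\ge1$. Ball's extension
theorem~\cite{ball} states the following. If a metric space has Markov type $2$
with constant $L$, then every $1$-Lipschitz map from one of its subsets to a
Hilbert space extends to a $CL$-Lipschitz map on the whole space.

If $(Y,\rho)$ has Markov type $p\le2$ with constant $L$, then
$(Y,\rho^{p/2})$ is a metric space of Markov type $2$ with constant $L^{p/2}$.
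This gives part 3. Part 2 follows from part 3 and the theorem of Naor, Peres,
Schramm and Sheffield~\cite{npss} that $\ell_p$, $2\le p<\infty$, has Markov
type $2$ with constant $O(\sqrt p)$.
\end{proof}

The last ingredient is an approximate inverse of the embedding. We obtain it by
the familiar device of inverting on a net and then extending.

\begin{lemma}\label{lem:inverse}
Let $(Y,\rho)$ have the $(p,K)$-extension property, let $A\subseteq G$ be
finite, and let $f:A\to Y$ be $1$-Lipschitz. Let $0<\eta\le1/2$ and $R>0$.
Suppose that $\rho(f(x),f(y))^p\ge R$ whenever $\|x-y\|_1\ge\eta d$. Then there
is a map $u:A\to(\R^2)^d$ such that for all $x,y\in A$,
\[
\|u(x)-\chi(x)\|^2\le32K^2\eta d\qquad\text{and}\qquad
\|u(x)-u(y)\|^2\le\frac{4K^2d}R\,\|x-y\|_1^p.
\]
\end{lemma}

\begin{proof}
Let $T\subseteq A$ be a maximal set such that $\rho(f(x),f(y))^p\ge2\eta R$ for
all distinct $x,y\in T$. We claim that for such $x$ and $y$,
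\[
\|\chi(x)-\chi(y)\|^2\le\frac{4d}R\,\rho(f(x),f(y))^p.
\]
We use~\eqref{eq:chi}. If $\|x-y\|_1<\eta d$, the left side is at most
$8\eta d$ and the right side is at least $8\eta d$. If $\|x-y\|_1\ge\eta d$,
the left side is at most $4d$ and the right side is at least $4d$.

The map $f(x)\mapsto\chi(x)$, defined on $f(T)$, therefore extends to a map
$\Phi$ on $f(A)$ with $\|\Phi(a)-\Phi(b)\|^2\le(4K^2d/R)\rho(a,b)^p$. Put
$u=\Phi\circ f$. The second assertion holds because $f$ is $1$-Lipschitz.

By the maximality of $T$, every $x\in A$ has some $x'\in T$ with
$\rho(f(x),f(x'))^p<2\eta R\le R$. The hypothesis on $f$ then gives
$\|x-x'\|_1<\eta d$. Since $u(x')=\chi(x')$,
\[
\|u(x)-\chi(x)\|\le\|u(x)-u(x')\|+\|\chi(x')-\chi(x)\|
\le(K+1)\sqrt{8\eta d}\le2K\sqrt{8\eta d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:distortion}]
Suppose that there is no such pair $x,y$. Then Lemma~\ref{lem:inverse} applies
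with $\eta=2^{-18}K^{-2}$ and $R=2^{14}K^2dk^{p-1}$, and gives a map $u$. For
$x\in U$ let $\bar x$ be a point of $A$ nearest to $x$, with ties broken by a
fixed order on $A$. Then $\|x-\bar x\|_1\le2k$, and $v(x)=u(\bar x)$ is a Borel
map. By~\eqref{eq:chi},
\[
\|v(x)-\chi(x)\|^2\le2\|u(\bar x)-\chi(\bar x)\|^2+2\|\chi(\bar x)-\chi(x)\|^2
\le2^{-12}d+32k\le2^{-11}d.
\]
Since $p\le2$, we also have
\[
\|v(x)-v(y)\|^2\le2^{-12}k^{1-p}\big(\|x-y\|_1+4k\big)^p
\le2^{-8}k\Big(1+\frac{\|x-y\|_1}k\Big)^2.
\]
Thus $v$ satisfies~\eqref{eq:close} and~\eqref{eq:slow}, which contradicts
Proposition~\ref{prop:universal}.

For the last assertion, take any embedding $f$ of $A$ in $Y$ and rescale $\rho$
so that $f$ has Lipschitz constant $1$. For the pair $x,y$ just found, the
distortion of $f$ is at least
\[
\frac{\|x-y\|_1}{\rho(f(x),f(y))}\ge
\frac{2^{-18}K^{-2}d}{(2^{14}K^2dk^{p-1})^{1/p}}
\ge2^{-32}K^{-4}\Big(\frac dk\Big)^{1-1/p}.\qedhere
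\]
\end{proof}

\paragraph{Remark.} Chang, Naor and Ren~\cite{cnr} proved that every $n$-point
subset of $\ell_1$ has Euclidean distortion $O(\sqrt{\log n})$, which matches
Enflo's bound for the cube. The natural Ramsey analogue would say that such a
set has a subset of size $n^{1-\varepsilon}$ with Euclidean distortion
$O(1/\sqrt\varepsilon)$. This is consistent with Theorem~\ref{thm:blmn}, but
Theorem~\ref{thm:cube} shows that it is false: distortion
$\Omega(\sqrt{\log(1/\varepsilon)/\varepsilon})$ may be needed.

\section{The Ramsey Problem for Hausdorff Dimension}\label{sec:hausdorff}

In this section $G=\R^d$, and we prove Theorem~\ref{thm:hausdorff}. The lower
bound holds for a weaker notion of dimension. The \emph{upper Minkowski
dimension} of a nonempty bounded set $E\subseteq\R^d$ is
\[
\overline{\dim}_M E=d-\liminf_{r\to0}\frac{\log\vol(E_r)}{\log r}.
\]
It does not depend on the norm used to define $E_r$, and
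$\overline{\dim}_M E\ge\dim_H E$; see~\cite[Chapter~5]{mattila}. We first show
that a set of large dimension is thick at some scale.

\begin{lemma}\label{lem:thick}
Let $k\ge1$ be an integer, let $s>0$, and let $E\subseteq\R^d$ be a bounded set
with $\overline{\dim}_M E>d-s$. Then there is $\lambda>0$ such that the set
$U=(\lambda E)_k$ is $(k,s)$-thick.
\end{lemma}

\begin{proof}
Let $g(r)=\vol(E_r)/r^s$. The function $\vol(E_r)$ is nondecreasing and right
continuous. Hence $g$ is upper semicontinuous, and attains its maximum on every
compact subinterval of $(0,\infty)$. By the assumption on the dimension,
$\limsup_{r\to0}g(r)=\infty$.

Choose $r_0<1$ such that $g(r_0)$ exceeds the maximum of $g$ on $[1,d+1]$, and
let $r$ maximize $g$ on $[r_0,1]$. Then $g(r')\le g(r)$ for all
$r'\in[r,d+1]$. In particular,
\[
\vol(E_{(j+1)r})\le(j+1)^s\vol(E_r)\qquad\text{for } j=1,\ldots,d.
\]
Take $\lambda=k/r$. Then $U=\lambda E_r$ and
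$U_{jk}\subseteq\lambda E_{(j+1)r}$, so $U$ is $(k,s)$-thick.
\end{proof}

This gives the counterpart of Theorem~\ref{thm:hosts} for $\ell_1^d$.

\begin{theorem}\label{thm:minkowski}
Let $Y$ have the $(p,K)$-extension property, and let $1\le m<d$ be integers.
Then every bounded set $E\subseteq\ell_1^d$ with $\overline{\dim}_M E>d-2m$ and
at least two points has a finite subset $A$ with
$c_Y(A)\ge cK^{-4}\Gamma^{1-1/p}$.
\end{theorem}

\begin{proof}
If $\Gamma\le2^{167}$, any two points of $E$ will do. Otherwise take $k$ from
Lemma~\ref{lem:scale}, so that $(k,2m)$ is admissible. By
Lemma~\ref{lem:thick} there is $\lambda>0$ for which $U=(\lambda E)_k$ is
$(k,2m)$-thick. Since $E$ is bounded, there is a finite set $A\subseteq E$ with
$\lambda E\subseteq(\lambda A)_k$. Then $U\subseteq(\lambda A)_{2k}$, and
Proposition~\ref{prop:distortion} gives
\[
c_Y(A)=c_Y(\lambda A)\ge2^{-32}K^{-4}(\Gamma/65)^{1-1/p}.\qedhere
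\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hausdorff}]
Let $\dim_H E\ge d-m$. Hausdorff dimension is countably stable, so $E$ has a
bounded subset whose Hausdorff dimension exceeds $\max\{0,d-2m\}$. The lower
bound follows by applying Theorem~\ref{thm:minkowski} and
Proposition~\ref{prop:hosts} to this subset.

For the upper bound, let $F$ be the subspace from Theorem~\ref{thm:gg}. Its
Hausdorff dimension is $d-m$. If $1<p\le2$ and $x\in F$, then H\"older's
inequality gives
\[
d^{-(1-1/p)}\|x\|_1\le\|x\|_p\le\|x\|_1^{2/p-1}\|x\|_2^{2-2/p}
\le C(\Gamma/d)^{1-1/p}\|x\|_1.
\]
Hence $c_p(F)\le C\Gamma^{1-1/p}$. For $p>2$, Dvoretzky's theorem gives
$c_p(F)\le c_2(F)\le C\sqrt\Gamma$.
\end{proof}

\paragraph{Remark.} The optimality of linear subspaces is a special feature of
$\ell_1^d$. Every subspace of $\ell_\infty^d$ of dimension at least $d/2$ has
Euclidean distortion $\Omega(\sqrt{d/\log d})$, by the results of Figiel,
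Lindenstrauss and Milman~\cite{flm}. On the other hand, by~\cite{mn},
$\ell_\infty^d$ has compact subsets of Hausdorff dimension at least $d/2$ with
bounded Euclidean distortion.

\medskip
We close with a question. Enflo's lower bound for the whole cube holds in every
host of Enflo type $2$, and in particular in every Hadamard space. Our proof
uses Lipschitz extension from the host into Hilbert space, which these
assumptions do not provide. We do not know whether Theorems~\ref{thm:hosts}
and~\ref{thm:minkowski}, with $p=2$, hold for such hosts.

\begin{thebibliography}{99}

\bibitem{ball} K.~Ball. Markov chains, Riesz transforms and Lipschitz maps.
\emph{Geom. Funct. Anal.} 2 (1992), 137--172.

\bibitem{blmn0} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. On metric
Ramsey-type phenomena. \emph{Ann. of Math.} 162 (2005), 643--709.

\bibitem{blmn1} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. Some low
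distortion metric Ramsey problems. \emph{Discrete Comput. Geom.} 33 (2005),
27--41.

\bibitem{bfm} J.~Bourgain, T.~Figiel and V.~Milman. On Hilbertian subsets of
finite metric spaces. \emph{Israel J. Math.} 55 (1986), 147--152.

\bibitem{cnr} A.~Chang, A.~Naor and K.~Ren. Random zero sets with local growth
guarantees. arXiv:2410.21931.

\bibitem{dvo} A.~Dvoretzky. Some results on convex bodies and Banach spaces. In
\emph{Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960)}, 123--160, 1961.

\bibitem{enflocube} P.~Enflo. On the nonexistence of uniform homeomorphisms
between $L_p$-spaces. \emph{Ark. Mat.} 8 (1969), 103--105.

\bibitem{enfloroundness} P.~Enflo. On a problem of Smirnov. \emph{Ark. Mat.} 8
(1969), 107--109.

\bibitem{flm} T.~Figiel, J.~Lindenstrauss and V.~Milman. The dimension of
almost spherical sections of convex bodies. \emph{Acta Math.} 139 (1977),
53--94.

\bibitem{fpru} S.~Foucart, A.~Pajor, H.~Rauhut and T.~Ullrich. The Gelfand
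widths of $\ell_p$-balls for $0<p\le1$. \emph{J. Complexity} 26 (2010),
629--640.

\bibitem{gg} A.~Garnaev and E.~Gluskin. The widths of a Euclidean ball.
\emph{Dokl. Akad. Nauk SSSR} 277 (1984), 1048--1052.

\bibitem{kk} M.~Karamanlis and C.~Kravaris. Metric embeddings of cubes into
dense subsets of cubes. arXiv:2603.04644.

\bibitem{kashin} B.~Kashin. The widths of certain finite-dimensional sets and
classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977),
334--351.

\bibitem{kirszbraun} M.~D.~Kirszbraun. \"Uber die zusammenziehende und
Lipschitzsche Transformationen. \emph{Fund. Math.} 22 (1934), 77--108.

\bibitem{lmm} J.~R.~Lee, M.~Mendel and M.~Moharrami. On the Hausdorff dimension
of ultrametric subsets in $\R^n$. arXiv:1205.2094.

\bibitem{ltw} C.~J.~Lennard, A.~M.~Tonge and A.~Weston. Generalized roundness
and negative type. \emph{Michigan Math. J.} 44 (1997), 37--45.

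\bibitem{mattila} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean
Spaces}. Cambridge University Press, 1995.

\bibitem{mn} M.~Mendel and A.~Naor. Ultrametric subsets with large Hausdorff
dimension. \emph{Invent. Math.} 192 (2013), 1--54.

\bibitem{minty} G.~J.~Minty. On the extension of Lipschitz, Lipschitz--H\"older
continuous, and monotone functions. \emph{Bull. Amer. Math. Soc.} 76 (1970),
334--339.

\bibitem{npss} A.~Naor, Y.~Peres, O.~Schramm and S.~Sheffield. Markov chains in
smooth Banach spaces and Gromov-hyperbolic metric spaces. \emph{Duke Math. J.}
134 (2006), 165--197.

\end{thebibliography}

\end{document}
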